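\documentclass[11pt]{article}
\usepackage[letterpaper, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks

\title{On the optimality of Selberg's upper bound sieve\\in large dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Selberg's sieve bounds the number of prime $k$-tuples by $2^kk!$ times the conjectured count. For $k=1$, the parity phenomenon shows that no sieve weights do better. Whether Selberg's weights are optimal in dimension larger than one is a long-standing question, and independent copies of the parity example explain only the factor $2^k$. We treat this as a question about limited independence. One event is attached to each prime, and a set of events is required to be independent only when the product of its primes is at most $D$. The best upper bound sieve then equals the largest possible probability that no event occurs.

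We prove that Selberg's sieve is asymptotically optimal, including its leading constant. In dimension $\kappa$, every upper bound sieve of level $D$ for the primes up to $D^{1/u}$ exceeds the expected density by a factor of at least $(1-o(1))\,2^\kappa e^{\gamma\kappa}\Gamma(\kappa+1)u^{-\kappa}$, where $o(1)\to0$ as $\kappa\to\infty$. This matches Selberg's bound uniformly for $0<u\le 2\kappa/\log\kappa$. In particular, sieve weights alone can improve the constant $2^kk!$ by at most a factor $1+o(1)$. A much shorter argument shows that, for every $\kappa\ge1$ and $u\le2$, the possible improvement is at most a factor $e\sqrt\kappa$.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A sieve estimates how many members of a sequence have no small prime factor, given only the number of multiples of each $d\le D$. The most widely used upper bound of this kind is Selberg's, whose weights are perfect squares. For admissible shifts $h_1,\dots,h_k$ with singular series $\mathfrak S$, it gives
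\begin{equation}
\label{eq:tuples}
\#\{n\le x:\ n+h_1,\dots,n+h_k\text{ are all prime}\}\le\bigl(2^kk!+o(1)\bigr)\,\mathfrak S\,\frac{x}{(\log x)^k};
\end{equation}
see~\cite[Chapter~5]{HR}. Hardy and Littlewood conjectured that the true constant is $1$. Squares form a small part of the cone of admissible weights, so one may ask how much of the loss $2^kk!$ comes from the restriction to squares.

\paragraph{Optimal sieves.} Finding the best weights is a linear programming problem~\cite{Selberg,HB}. Its dual asks for a probability distribution that has the prescribed low-order moments and leaves as much mass as possible unsifted. The work closest to ours falls into three groups.

\begin{description}
\item[Dimension at most one.] In dimension one, Selberg showed that the integers with an odd number of prime factors are extremal, so the factor $2$ cannot be lowered. The sieve of Rosser and Iwaniec~\cite{Iwaniec} is optimal in dimensions $1/2$ and $1$. In dimension $1/2$ it is strictly better than Selberg's, so squares are not always the best choice.
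\item[Dimension larger than one.] Ankeny and Onishi~\cite{AO} computed the bound given by Selberg's weights in every dimension. The sieve of Diamond, Halberstam, and Richert~\cite{DH} improves it when the level is a large power of the sifting range, and coincides with it otherwise. Brady~\cite{Brady} found further iteration rules in dimensions slightly above one. We know of no matching extremal example in any dimension larger than one.
\item[Primes of equal size.] If all primes are given the same size, the dual problem becomes that of maximizing the probability that $k$-wise independent bits all vanish. This model was studied by Selberg~\cite{Selberg} and Brady~\cite{Brady}. Benjamini, Gurel-Gurevich, and Peled~\cite{BGP} obtained the bound given by squares, and Peled, Yadin, and Yehudayoff~\cite{PYY} showed that it is nearly tight. Symmetry reduces this model to polynomials in one variable. No such reduction is available when the sizes vary.
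\end{description}

\paragraph{A hidden constraint.} Our approach has a parallel in the study of random $3$-SAT with $k$-wise independent clauses by Caragiannis, Gravin, and Jiang~\cite{CGJ}. They prove that a bound given by a quadratic statistic is tight by planting XOR constraints. The characters of these constraints cannot be seen by statistics of low degree, and the remaining discrepancy is removed by mixing in a few degenerate instances. We work with a constraint that takes values in the circle. Such a constraint has infinitely many characters. We show that all characters of order at least two are invisible to every sieve. The first character is visible, and what it measures is the weight of a single degenerate outcome, namely that no prime divides.

\subsection{Problem formulation}
\label{sec:formulation}

A \emph{density of dimension $\kappa>0$} is a multiplicative function $g$ on squarefree integers with $0\le g(p)<1$ and $\sum_{p\le x}g(p)\log p=\kappa\log x+O(1)$. Let $P(Z)=\prod_{p\le Z}p$ and $V(Z)=\prod_{p\le Z}(1-g(p))$. An \emph{upper bound sieve} of range $Z$ and level $D$ is a family of reals $\lambda_d$, supported on the divisors $d\le D$ of $P(Z)$, such that
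\[
\lambda_1=1\qquad\text{and}\qquad f(n):=\sum_{d\mid n}\lambda_d\ge0\quad\text{for all }n\mid P(Z).
\]
Let $M_g(Z,D)$ be the least possible value of the main term $\sum_d\lambda_dg(d)$. By linear programming duality, it is also the largest probability that none of the events $(E_p)_{p\le Z}$ occurs, subject to $\Pr[\bigcap_{p\mid d}E_p]=g(d)$ for all divisors $d\le D$ of $P(Z)$. For $u>0$, define
\[
F_g(u)=\liminf_{D\to\infty}\frac{M_g(D^{1/u},D)}{V(D^{1/u})}.
\]

Put $A_\kappa=2^\kappa e^{\gamma\kappa}\Gamma(\kappa+1)$, where $\gamma$ is Euler's constant. Let $\sigma_\kappa$ be the positive continuous function given by
\begin{equation}
\label{eq:sigma}
\sigma_\kappa(u)=u^\kappa/A_\kappa\quad(0<u\le2),\qquad
\bigl(u^{-\kappa}\sigma_\kappa(u)\bigr)'=-\kappa u^{-\kappa-1}\sigma_\kappa(u-2)\quad(u>2).
\end{equation}
Selberg's sieve gives
\begin{equation}
\label{eq:selberg}
F_g(u)\le1/\sigma_\kappa(u),
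\end{equation}
even with $\limsup$ in place of $\liminf$; see~\cite{AO} or~\cite[Chapter~6]{HR}. Our question is the following.
\begin{quote}
By how much can arbitrary sieve weights improve on~\eqref{eq:selberg} when $\kappa>1$?
\end{quote}

\paragraph{Reasonable expectations.} For $u\le2$, the upper bound is $(2e^\gamma/u)^\kappa\,\Gamma(\kappa+1)$. For integer $\kappa$, superposing $\kappa$ independent copies of the parity example gives a density with $F_g(u)\ge(2e^\gamma/u)^\kappa$. This leaves a gap of $\kappa!$, and we are not aware of a published lower bound with factorial growth. A first goal is to recover the factorial up to lower-order factors. The most one can hope for as $\kappa\to\infty$ is that the ratio of the two sides of~\eqref{eq:selberg} tends to $1$.

\subsection{Our results}
\label{sec:results}

\paragraph{Every dimension.} \textbf{Theorem~\ref{thm:all}} states that $F_g(u)\ge(2e^{\gamma-1}\kappa/u)^\kappa$ for all $\kappa$ and $u$. Thus, for $\kappa\ge1$ and $u\le2$, Selberg's sieve is within a factor $e\sqrt\kappa$ of the optimum.

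\paragraph{Large dimension.} Our main result, \textbf{Theorem~\ref{thm:main}}, removes this factor. It shows that
\[
F_g(u)=\frac{1+o(1)}{\sigma_\kappa(u)}\qquad(\kappa\to\infty),
\]
uniformly over all densities $g$ of dimension $\kappa$ and all $0<u\le2\kappa/\log\kappa$. For the density of a $k$-tuple we have $V(D)\sim\mathfrak Se^{-\gamma k}(\log D)^{-k}$. Hence sieve weights of level $x$ cannot replace the constant in~\eqref{eq:tuples} by anything smaller than $(1-o(1))2^kk!$ as $k\to\infty$.

The theorem is asymptotic, and it does not decide whether~\eqref{eq:selberg} is an equality for a fixed $\kappa>1$. It also places no limit on methods that use further arithmetic information, such as the Bombieri--Vinogradov theorem.

\subsection{Roadmap}

Section~\ref{sec:prelim} turns a sieve into a point process. Section~\ref{sec:all} proves a maximum principle for such processes and, as a warm-up, deduces the bound for every dimension. Section~\ref{sec:main} proves the main theorem. It relies on one elementary integral inequality, which is established in Section~\ref{sec:integral}.

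\section{Preliminaries}
\label{sec:prelim}

A sieve of level $D$ involves only primes up to $D$, so, whatever its range, it is also a sieve of range $D$. Hence $M_g(Z,D)\ge M_g(D,D)$. Since $V(D)/V(D^{1/u})\to u^{-\kappa}$, we get
\begin{equation}
\label{eq:reduce}
F_g(u)\ge u^{-\kappa}F_g(1).
\end{equation}
It therefore suffices to bound $F_g(1)$. We set $s=2\kappa$ and give the prime $p$ the \emph{size} $t_p=s\log p/\log D$. The condition $d\le D$ then says that the sizes of the prime factors of $d$ sum to at most $s$.

Fix a cutoff $\delta\in(0,s)$ and let $I=[\delta,s]$. A \emph{configuration} $S$ is a finite multiset of points of $I$, and $\mu_S$ is its counting measure. For a probability distribution $\nu$ on configurations and a continuous $\xi:I\to\mathbb C$, we write
\[
\Psi(\xi)=\E_{S\sim\nu}\prod_{t\in S}\xi(t).
\]
Note that $\Psi(0)=\nu(\emptyset)$, and that $|\Psi(\xi)|\le1$ when $|\xi|\equiv1$.

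\subsection{Sieves as point processes}

\begin{definition}[Sieve process]
\label{def:process}
The distribution $\nu$ is a sieve process if $|S|$ has finite exponential moments of all orders and there is a finite signed measure $\ell$ on the configurations $T$ with $\sum_{t\in T}t\le s$ such that, for every continuous $\xi$,
\begin{equation}
\label{eq:process}
\Psi(\xi)=\exp\Bigl(\kappa\int_I(\xi(t)-1)\frac{dt}t\Bigr)\int\prod_{t\in T}\xi(t)\,d\ell(T).
\end{equation}
\end{definition}

\begin{lemma}
\label{lem:transfer}
For every density $g$ of dimension $\kappa$ and every cutoff $\delta$, there is a sieve process with $\nu(\emptyset)\ge1/F_g(1)$.
\end{lemma}

\begin{proof}
Let $D\to\infty$ along a sequence that attains $F_g(1)$, and take optimal weights $\lambda_d$ of range and level $D$. Call $p$ large if $t_p\in I$. Let $n$ be the random product that contains each large prime $p$ independently with probability $g(p)$. Put $m=\E f(n)$ and $V_1=\Pr[n=1]$, so that $V_1\to(\delta/s)^\kappa$.

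The main term $M_g(D,D)$ is the expectation of $f$ when all primes up to $D$ are sampled in this way. As $f\ge0$, we have $M_g(D,D)\ge mV(D)/V_1$. Reweight the law of $n$ by $f(n)/m$, and let $\nu_D$ be the resulting law of the configuration $\{t_p:p\mid n\}$. Then
\[
\nu_D(\emptyset)=V_1/m\ge V(D)/M_g(D,D).
\]
In the rest of the proof, sums and products involve large primes only. Expanding $f$ gives
\begin{equation}
\label{eq:discrete}
\E_{\nu_D}\prod_{t\in S}\xi(t)=\prod_p\bigl(1+g(p)(\xi(t_p)-1)\bigr)\sum_d\frac{\lambda_dg(d)}m\prod_{p\mid d}\frac{\xi(t_p)}{1+g(p)(\xi(t_p)-1)}.
\end{equation}
M\"obius inversion yields $|\lambda_d|\le\sum_{e\mid d}f(e)$, and so
\[
\sum_d|\lambda_d|g(d)\le\prod_p(1+g(p))\sum_ef(e)g(e)\le m/V_1^2.
\]
Thus the coefficients $\lambda_dg(d)/m$ define signed measures of bounded total variation on the compact space of configurations with sum at most $s$. Along a subsequence they converge weakly to some $\ell$.

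Each $d$ has at most $s/\delta$ prime factors, $\max_pg(p)\to0$, and the measure with mass $g(p)$ at $t_p$ converges weakly to $\kappa\,dt/t$ on $I$. Hence~\eqref{eq:discrete} converges to the right side of~\eqref{eq:process}. Taking $\xi$ constant shows that each exponential moment of $|S|$ stays bounded. A further subsequence of $\nu_D$ therefore converges weakly to a sieve process $\nu$, and $\nu(\emptyset)=\lim\nu_D(\emptyset)$.
\end{proof}

\section{A lower bound for $F_g(u)$ in every dimension}
\label{sec:all}

We start with a bound that is off by a factor of order $\sqrt\kappa$. Its two lemmas will be used again in Section~\ref{sec:main}.

\begin{theorem}
\label{thm:all}
For every density $g$ of dimension $\kappa>0$ and every $u>0$, we have $F_g(u)\ge(2e^{\gamma-1}\kappa/u)^\kappa$. In particular, $F_g(u)\sigma_\kappa(u)\ge1/(e\sqrt\kappa)$ when $\kappa\ge1$ and $u\le2$.
\end{theorem}

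Parity is the character $\prod_{t\in S}\xi(t)$ with $\xi\equiv-1$. We replace it by an analytic family of characters. The argument is of the same type as the classical Bernstein--Walsh inequality for polynomials.

\begin{lemma}
\label{lem:max}
Let $\nu$ be a sieve process, and let $(B_t)_{t\in I}$ be a continuous family of M\"obius automorphisms of the unit disc. For $\Re\tau\ge0$, put $\xi_\tau(t)=e^{\tau t}B_t(e^{-\tau t})$ and
\[
H(\tau)=e^{-\tau s}\,\Psi(\xi_\tau)\exp\Bigl(-\kappa\int_I\bigl(B_t(0)e^{\tau t}-\overline{B_t(0)}e^{-\tau t}\bigr)\frac{dt}t\Bigr).
\]
Then $H$ is continuous, holomorphic for $\Re\tau>0$, and satisfies $|H|\le1$.
\end{lemma}

\begin{proof}
Write $w=e^{-\tau t}$. By~\eqref{eq:process},
\[
H(\tau)=\exp\Bigl(\kappa\int_I\Bigl(\frac{B_t(w)-B_t(0)}w+\overline{B_t(0)}w-1\Bigr)\frac{dt}t\Bigr)\int e^{-\tau(s-\sum_{t\in T}t)}\prod_{t\in T}B_t(e^{-\tau t})\,d\ell(T).
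\]
Both factors are continuous, holomorphic in the interior, and bounded. For the first we use $|B_t(w)-B_t(0)|\le2|w|$, and for the second we use $\sum_{t\in T}t\le s$. When $\Re\tau=0$, we have $|\xi_\tau|\equiv1$ and both exponents in the definition of $H$ are imaginary, so $|H|\le1$. The Phragm\'en--Lindel\"of principle extends this bound to the half-plane.
\end{proof}

\begin{lemma}
\label{lem:growth}
Let $\nu$ be a sieve process, $\tau>0$, and $w=e^{-\tau t}$. If $\xi$ is continuous and $w|\xi|<1$ on $I$, then
\[
\log|\Psi(\xi)|\le\tau s+\kappa\int_I\frac{1-w^2}{1-w^4|\xi|^2}\Bigl((1-w^2)(\Re\xi-1)+w^2(|\xi|^2-1)\Bigr)\frac{dt}t.
\]
\end{lemma}

\begin{proof}
The points at pseudo-hyperbolic distance $w$ from $w\xi$ form a Euclidean circle whose center and radius are
\[
\frac{(1-w^2)w\xi}{1-w^4|\xi|^2}\qquad\text{and}\qquad\frac{w(1-w^2|\xi|^2)}{1-w^4|\xi|^2};
\]
see~\cite[Chapter~I]{Garnett}. Let $\beta_t$ be its leftmost point. There is a unique automorphism with $B_t(0)=\beta_t$ and $B_t(w)=w\xi(t)$, and it depends continuously on $t$. Lemma~\ref{lem:max} gives
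\[
\log|\Psi(\xi)|\le\tau s+\kappa\int_I(w^{-1}-w)\Re\beta_t\,\frac{dt}t,
\]
which is the stated bound.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
Recall the identity
\begin{equation}
\label{eq:ein}
\int_0^x(1-e^{-t})\frac{dt}t=\log x+\gamma+\int_x^\infty e^{-t}\frac{dt}t.
\end{equation}
Lemma~\ref{lem:growth} with $\xi=0$ and $\tau=1/2$ gives $\log\nu(\emptyset)\le\kappa-\kappa(\log(2\kappa)+\gamma-\delta)$. Apply Lemma~\ref{lem:transfer}, let $\delta\to0$, and use~\eqref{eq:reduce}. The second assertion follows from $\Gamma(\kappa+1)\le e\sqrt\kappa\,(\kappa/e)^\kappa$ for $\kappa\ge1$.
\end{proof}

\section{A tight lower bound for $F_g(u)$ in large dimension}
\label{sec:main}

\begin{theorem}
\label{thm:main}
As $\kappa\to\infty$, we have $F_g(u)\ge(1-o(1))A_\kappa u^{-\kappa}$, uniformly over all densities $g$ of dimension $\kappa$ and all $u>0$. Consequently, $F_g(u)\sigma_\kappa(u)\to1$ uniformly for $0<u\le2\kappa/\log\kappa$.
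\end{theorem}

\begin{proof}
Fix an integer $J\ge2$, and let $\nu$ be a sieve process with cutoff $\delta=\kappa^{-2}$. We will show that
\begin{equation}
\label{eq:goal}
A_\kappa\,\nu(\emptyset)\le\frac J{J-1}+o(1).
\end{equation}
All estimates are uniform in $\nu$. We write $X\lesssim Y$ or $X=\widetilde O(Y)$ if $|X|\le(\log\kappa)^CY$ for large $\kappa$. Constants may depend on $J$ and on the number of derivatives taken.

The plan is to attach an angle $\Phi$ to a configuration and to study the Fourier coefficients of its distribution under $\nu$. Lemma~\ref{lem:first} relates the first coefficient to $\nu(\emptyset)$, and Lemma~\ref{lem:higher} shows that the next ones are negligible. Both lemmas concern averages of characters, and Lemma~\ref{lem:phase} identifies these averages as Fourier coefficients of one positive measure. Positivity then forces the first coefficient to be at most about one half of the total mass, which gives~\eqref{eq:goal}.

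\paragraph{Characters and localization.} Put $\eps=\kappa^{-0.8}$ and $b=\kappa^{-0.49}$. For $\Re z>0$, let $\alpha_z(t)=1-e^{-zt}$, let $\mu_z$ be the measure $\kappa|\alpha_z(t)|^2\,dt/t$ on $I$, and let
\[
L_S(z)=\kappa z+\kappa\int_Ie^{-zt}\frac{dt}t+\sum_{t\in S}\log\alpha_z(t).
\]
For real $\theta$, write $z_\theta=\frac12+i\theta$. We call $\theta$ \emph{good} if $(\log\kappa)^{-2}\le|\theta|\le(\log\kappa)^2$, and we denote the set of good values by $\mathcal G$.

For a smooth function $\varphi$ on $[0,\infty)$ that vanishes at infinity and a finite signed measure $\mu$ on $I$, define
\[
\ip\varphi\mu=\int\varphi\,d\mu,\qquad\|\varphi\|^2=\int_0^\infty e^{t/2}|\varphi'(t)|^2dt,\qquad\|\mu\|_*^2=\int_0^\infty e^{-t/2}\mu([0,t])^2dt.
\]
Since $\ip\varphi\mu=-\int_0^\infty\varphi'(t)\mu([0,t])\,dt$, we have $|\ip\varphi\mu|\le\|\varphi\|\,\|\mu\|_*$. Let $\mathsf B$ be a standard Brownian motion and put $\eta(t)=\eps\int_t^\infty e^{-v/4}d\mathsf B_v$. This is a continuous Gaussian process with $\E\,\eta(t)^2=2\eps^2e^{-t/2}$, and
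\begin{equation}
\label{eq:Lambda}
\Lambda_z(S):=\exp\bigl(-\tfrac12\eps^2\|\mu_S-\mu_z\|_*^2\bigr)=\E_\eta\,e^{i\ip\eta{\mu_S-\mu_z}}.
\end{equation}

In the region $0.4\le\Re z\le0.6$, $|z|\le2(\log\kappa)^2$, we have for each fixed $k\ge1$
\begin{equation}
\label{eq:smooth}
\|\partial_z^k\log\alpha_z\|\lesssim1,\qquad\|\nabla^k\mu_z\|_*\lesssim\kappa,\qquad|\nabla^k\Lambda_z(S)|\lesssim(\eps\kappa)^k,
\end{equation}
where $\nabla$ acts on $\Re z$ and $\Im z$. For the first bound, $z^k\partial_z^k\log\alpha_z(t)$ is a function of $zt$ that is holomorphic at $0$, which covers $t\le1/|z|$. For larger $t$, we have $1/|\alpha_z(t)|\lesssim1$ and $|e^{-zt}|\le e^{-0.4t}$. The second bound holds even in total variation, since $\int_Idt/t\lesssim1$. The third follows from the second, because $x\mapsto e^{-\|x\|^2/2}$ has bounded derivatives of each order on a Hilbert space.

Fix a smooth even $\chi:\mathbb R\to[0,1]$, supported in $[-1,1]$, with $\chi(0)=1$ and $\int\chi=1$. Define
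\begin{align*}
\Theta_j(z)&=\E_{S\sim\nu}\bigl[\Lambda_z(S)\,e^{2ij\Im L_S(z)}\bigr],\\
T_j(\theta)&=\iint\chi(v_1/b)\,\chi(v_2/b)\,\Theta_j\bigl((1+v_1)(z_\theta+iv_2)\bigr)\,dv_1\,dv_2.
\end{align*}
For good $\theta$, only points with $|z-z_\theta|\lesssim b$ contribute to $T_j(\theta)$.

\paragraph{Evaluating the first character.}

\begin{lemma}
\label{lem:first}
There is a continuous function $G$ on $\Re\tau\ge0$, holomorphic in the interior, such that $|G|\le b^2$ and
\[
G(-i\theta)=T_1(\theta)+\widetilde O(\kappa^{-1.58})\quad(\theta\in\mathbb R),\qquad
\frac\kappa b\,G(1/2)=(1+o(1))A_\kappa\nu(\emptyset)+o(1).
\]
\end{lemma}

\begin{proof}
Let $\sigma\in[0.4,0.6]$ and $r=e^{-\sigma t}$. Apply Lemma~\ref{lem:max} with
\[
B_t(w)=e^{i\eta(t)}\frac{w-r}{1-rw}.
\]
Multiply the resulting function by the unimodular constant $\exp(-i\kappa\int_I(1+r^2)\eta\,dt/t)$ and average over $\eta$. Call the result $H_\sigma$. It is holomorphic and bounded by $1$.

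At $\tau=-i\theta$ we have $\xi_\tau=e^{i\eta}\alpha_z/\overline{\alpha_z}$, where $z=\sigma+i\theta$. The factors other than $\Psi(\xi_\tau)$ are unimodular, with total phase
\[
2\kappa\theta+\kappa\int_I\bigl(2r\sin(\eta-\theta t)-(1+r^2)\eta\bigr)\frac{dt}t
=2\kappa\Im\Bigl(z+\int_Ie^{-zt}\frac{dt}t\Bigr)-\ip\eta{\mu_z}+O\Bigl(\kappa\int_I\eta^2\frac{dt}t\Bigr).
\]
The error has expectation $\widetilde O(\kappa\eps^2)$. By~\eqref{eq:Lambda},
\begin{equation}
\label{eq:boundary}
H_\sigma(-i\theta)=\Theta_1(\sigma+i\theta)+\widetilde O(\kappa^{-0.6}).
\end{equation}

At $\tau=\sigma$ we have $\xi_\tau=0$, and therefore
\[
H_\sigma(\sigma)=\nu(\emptyset)\exp\Bigl(-2\kappa\sigma+\kappa\int_I(1-r^2)\frac{dt}t\Bigr)\,\E_\eta\,e^{R},
\]
where $R=\kappa\int_I\bigl((1-r^2)(\cos\eta-1)+i(1+r^2)(\sin\eta-\eta)\bigr)dt/t$. Since $\Re R\le0$, we get $|\E e^R-1|\le\E|R|=o(1)$. Writing $2\sigma=1+v_1$ and using~\eqref{eq:ein}, we obtain
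\begin{equation}
\label{eq:interior}
H_\sigma(\sigma)=(1+o(1))\,\nu(\emptyset)\,(2e^{\gamma-1}\kappa)^\kappa\,e^{\kappa(\log(1+v_1)-v_1)}.
\end{equation}

Now define
\[
G(\tau)=\iint\chi(v_1/b)\,\chi(v_2/b)\,H_{(1+v_1)/2}\bigl((1+v_1)(\tau-iv_2)\bigr)\,dv_1\,dv_2.
\]
Then $|G|\le b^2$, and~\eqref{eq:boundary} gives the boundary values. At $\tau=1/2$, expand the $H$-factor in $v_2$ around the point $\sigma$. The linear term integrates to zero because $\chi$ is even. By Cauchy's estimate, the remainder contributes $O(b^4)=o(b/\kappa)$. Since $b\sqrt\kappa\to\infty$ and $\kappa b^3\to0$, equation~\eqref{eq:interior} shows that the constant term contributes
\[
(1+o(1))\,b\sqrt{2\pi/\kappa}\,(2e^{\gamma-1}\kappa)^\kappa\,\nu(\emptyset).
\]
Stirling's formula gives $A_\kappa\sim\sqrt{2\pi\kappa}\,(2e^{\gamma-1}\kappa)^\kappa$, and the lemma follows.
\end{proof}

\paragraph{Bounding the higher characters.} Write $\alpha=\alpha_{z_\theta}(t)$, $a=\arg\alpha\in(-\pi/2,\pi/2)$, and $W=|\alpha|^2/\Re\alpha$. Since $|1-\alpha|<1$, we have $0<W<2$. Define
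\begin{equation}
\label{eq:Delta}
\Delta_j(\theta)=\int_0^\infty W\,\bigl(\sin^2(ja)-\sin^2a\bigr)\,dt.
\end{equation}
Theorem~\ref{thm:integral} below shows that $\Delta_j(\theta)\ge c_j\min\{|\theta|,|\theta|^{-1}\}^2$ with $c_j>0$, for every $j\ge2$.

\begin{lemma}
\label{lem:higher}
For good $\theta$ and $2\le j\le J$, we have $T_j(\theta)=O(\kappa^{-10})$.
\end{lemma}

\begin{proof}
It suffices to bound $\Theta_j(z)$ for $|z-z_\theta|\lesssim b$. Put $x=2/W=2\Re(1/\alpha)>1$ and
\[
y(t)=\eps t\,(2-x)=-2\eps\Re\frac t{e^{z_\theta t}-1}.
\]
Then $|y(t)|\le2\eps t/(e^{t/2}-1)\le4\eps$, and $\|y\|\lesssim\eps$ by~\eqref{eq:smooth}.

We first perform a Cameron--Martin shift. The Gaussian variable $Y=-\eps^{-1}\int_0^\infty e^{v/4}y'(v)\,d\mathsf B_v$ has variance $\|y\|^2/\eps^2$, and its covariance with $\ip\eta\mu$ is $\ip y\mu$. Hence
\[
\Lambda_z(S)=e^{\|y\|^2/(2\eps^2)}\,\E_\eta\bigl[e^{iY}e^{\ip{y+i\eta}{\mu_S-\mu_z}}\bigr].
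\]
Averaging over $S$ gives
\begin{equation}
\label{eq:shift}
|\Theta_j(z)|\le e^{\widetilde O(1)-\ip y{\mu_z}}\,\E_\eta\bigl|\Psi(e^{y+i\psi})\bigr|,\qquad\text{where }\psi=2j\arg\alpha_z+\eta.
\end{equation}

As $x>1$, Lemma~\ref{lem:growth} applies with $\tau=\eps$. It yields $\log|\Psi(e^{y+i\psi})|\le2\eps\kappa+\kappa\int_IU(t,\psi(t))\,dt$, where
\[
U(t,\psi)=\frac{1-e^{-2\eps t}}{1-e^{-2\eps tx}}\cdot\frac{(1-e^{-2\eps t})(e^y\cos\psi-1)+e^{-2\eps t}(e^{2y}-1)}t.
\]
The first fraction is at most $1$, so $U$ is $3\eps$-Lipschitz in $\psi$. Replacing $\psi$ by $2ja$ therefore changes the bound by at most $3\eps\kappa\int_I|\eta|\,dt+\widetilde O(\eps\kappa b)$. Here $\eps\kappa b=\kappa^{-0.29}$. Moreover, $\eps^{-1}\int_0^\infty|\eta|\,dt$ has Gaussian tails and $\eps^2\kappa\to0$. Thus this replacement costs a bounded factor in~\eqref{eq:shift}. So does replacing $\mu_z$ by $\mu_{z_\theta}$.

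Since $tx\le2t+4$, the first fraction in $U$ equals $(1+O(\eps(1+t)))/x$. Also, $|2-x|/x$ and $1-\cos(2ja)$ are both $O(e^{-t/2})$. Expanding the second fraction, we find
\[
U(t,2ja)=\frac{2\eps}x\bigl(\cos(2ja)+1-x\bigr)+O\bigl(\eps^2(1+t)^2e^{-t/2}\bigr).
\]
We insert this in~\eqref{eq:shift} and extend the integrals to $(0,\infty)$, at a cost of $o(1)$ in the exponent. This gives
\[
\log|\Theta_j(z)|\le\eps\kappa\Bigl(2+\int_0^\infty\bigl(2W\cos^2(ja)-2-(2-x)|\alpha|^2\bigr)dt\Bigr)+\widetilde O(1).
\]
Now $x|\alpha|^2=2W\cos^2a=2\Re\alpha$. For $j=1$, the integrand would thus be $-2|1-\alpha|^2=-2e^{-t}$, and the expression in parentheses would vanish. Subtracting this case, we conclude that
\[
\log|\Theta_j(z)|\le-2\kappa^{0.2}\Delta_j(\theta)+\widetilde O(1).
\]
The lemma follows because $\Delta_j(\theta)\ge c_j(\log\kappa)^{-4}$ for good $\theta$.
\end{proof}

\paragraph{Identifying the angle.} The next function describes the second derivative of $L_S$. For $\Re z\le1/2$, let
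\[
K(z)=\int_0^\infty t\,\frac{e^{-t}-e^{-2(1-z)t}}{1-e^{-(1-z)t}}\,dt.
\]

\begin{claim}
\label{cl:K}
The function $K$ is bounded, continuous, and holomorphic in the interior. Moreover, $K(0)=1$ and $|K(z_\theta)|\ge c\min\{|\theta|,1\}$ for an absolute constant $c>0$.
\end{claim}

\begin{proof}
The integrand has modulus at most $2te^{-t}/(1-e^{-t/2})$, and it equals $te^{-t}$ at $z=0$. This proves everything except the lower bound. Put $v=1/(1-z)$. Expanding the denominator as a geometric series gives
\[
K(z)=v^2\sum_{n\ge0}\Bigl(\frac1{(n+v)^2}-\frac1{(n+2)^2}\Bigr)
=(2-v)\,v^2\sum_{n\ge0}\Bigl(\frac1{(n+v)(n+2)^2}+\frac1{(n+v)^2(n+2)}\Bigr).
\]
For $z=z_\theta$, the point $v$ lies on the circle $|v-1|=1$ and $\Re v>0$. The last sum does not vanish there: its terms are positive if $v$ is real, and otherwise their imaginary parts all have the sign of $-\Im v$. Also, $K(z)/(2-v)\to1/2$ as $v\to0$. By compactness, $|K(z_\theta)|$ is at least a constant times $|2-v|=2|\theta|/|z_\theta|$.
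\end{proof}

\begin{lemma}
\label{lem:phase}
For each good $\theta$ there is a finite positive measure on the circle, whose moments $m_j(\theta)=\int e^{ij\Phi}$ satisfy $\int_{\mathcal G}m_0(\theta)\,d\theta\le2b$ and
\[
\int_{\mathcal G}\Bigl|\frac{j\kappa|K(z_\theta)|}{2\pi}\,T_j(\theta)-m_j(\theta)\Bigr|\,d\theta=o(b)\qquad(1\le j\le J).
\]
\end{lemma}

\begin{proof}
Say that $S$ is \emph{near} a good $\theta$ if $\|\mu_S-\mu_{z_\theta}\|_*\le\kappa^{0.8}\log\kappa$. If $\mu_S$ is replaced by $\mu_{z_\theta}$ in the formulas for $L_S'(z_\theta)$ and $L_S''(z_\theta)$, they become
\[
\kappa-\kappa\int_Ie^{-t}dt=o(1)\qquad\text{and}\qquad
\kappa\int_It\,\frac{e^{-t}-e^{-2z_\theta t}}{1-e^{-z_\theta t}}\,dt=\kappa\overline{K(z_\theta)}+o(1).
\]
So, when $S$ is near $\theta$, the bounds~\eqref{eq:smooth} give
\[
L_S'(z_\theta)\lesssim\kappa^{0.8},\qquad L_S''(z_\theta)-\kappa\overline{K(z_\theta)}\lesssim\kappa^{0.8},\qquad L_S^{(k)}(z)\lesssim\kappa\quad(k\ge1),
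\]
where the last bound holds on the disc $|z-z_\theta|\le\kappa^{-0.1}$. Claim~\ref{cl:K} gives $1/|K(z_\theta)|\lesssim1$. By Rouch\'e's theorem, $L_S'$ has exactly one zero $z_S$ in this disc. It satisfies $|z_S-z_\theta|\lesssim\kappa^{-0.2}$, and $|L_S'(z)|\gtrsim\kappa|z-z_S|$ throughout the disc.

We next check that $z_S$ depends only on $S$ and the sign of $\theta$. Indeed,
\[
\ip{te^{-t}}{\mu_{z_\theta}}=\kappa\Bigl(\frac32-\frac3{9/4+\theta^2}\Bigr)+o(1).
\]
If $S$ is near two good values $\theta,\theta'$ of the same sign, this forces $|\theta-\theta'|\lesssim\kappa^{-0.2}$, and so they give the same zero.

Let $\chi_\theta(z)$ denote $\chi(v_1/b)\chi(v_2/b)$ as a function of $z=(1+v_1)(z_\theta+iv_2)$. Since $v_2=\Im z/(2\Re z)-\theta$, we have $\int\chi_\theta(z)\,d\theta\le b$ for each $z$. Define
\[
m_j(\theta)=\E_{S\sim\nu}\Bigl[\mathbf 1\{S\text{ is near }\theta\}\,\chi_\theta(z_S)\,\Lambda_{z_S}(S)\,e^{ij\Phi}\Bigr],\qquad\Phi=2\Im L_S(z_S).
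\]
These are the moments of a positive measure. Each $S$ has at most two points $z_S$, so $\int_{\mathcal G}m_0\le2b$.

With $dA$ denoting area, we have $T_j(\theta)=\E_{S\sim\nu}\,I_j(S,\theta)$, where
\[
I_j(S,\theta)=\int\phi(z)\,e^{2ij\Im L_S(z)}\,dA(z),\qquad\phi(z)=\frac{\chi_\theta(z)\Lambda_z(S)}{\Re z}.
\]
The amplitude $\phi$ is supported in $|z-z_\theta|\lesssim b$, and $|\nabla^k\phi|\lesssim b^{-k}$ by~\eqref{eq:smooth}. There are three cases.

\emph{Case 1: $S$ is not near $\theta$.} Then $\Lambda_z(S)\le e^{-(\log\kappa)^2/3}$ on the support of $\phi$. Hence $I_j=O(\kappa^{-10})$, and $S$ does not contribute to $m_j(\theta)$.

\emph{Case 2: $S$ is near $\theta$ and $|z_S-z_\theta|>\kappa^{-0.48}$.} Again $S$ does not contribute to $m_j(\theta)$. In the variable $(z-z_\theta)/b$, the phase has gradient $\gtrsim\kappa^{0.03}$ on the support, while its higher derivatives are $\lesssim\kappa b^2=\kappa^{0.02}$. Repeated integration by parts gives $I_j=O(\kappa^{-10})$.

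\emph{Case 3: $S$ is near $\theta$ and $|z_S-z_\theta|\le\kappa^{-0.48}$.} Put $q=jL_S''(z_S)$, so that $|q|=j\kappa|K(z_\theta)|(1+\widetilde O(\kappa^{-0.2}))$. On the support of $\phi$, Taylor's theorem gives
\[
2j\Im L_S(z)=j\Phi+\Im\bigl(q(z-z_S)^2\bigr)+\widetilde O(\kappa^{-0.44}).
\]
Dropping the error changes $I_j$ by $\widetilde O(\kappa^{-1.42})$. The Fourier transform of $e^{i\Im(qz^2)}$ at the frequency $\omega\in\mathbb R^2$ is $\pi/|q|$ times a unimodular factor whose phase is $O(|\omega|^2/|q|)$. By Parseval's identity,
\[
\int\phi(z)\,e^{i\Im(q(z-z_S)^2)}\,dA(z)=\frac\pi{|q|}\Bigl(\phi(z_S)+O\Bigl(\frac1{|q|}\int|\omega|^2|\widehat\phi(\omega)|\,d\omega\Bigr)\Bigr).
\]
The error inside the parentheses is $\widetilde O(1/(\kappa b^2))=\widetilde O(\kappa^{-0.02})$. Since $\Re z_S=1/2+O(\kappa^{-0.48})$, we obtain
\[
\frac{j\kappa|K(z_\theta)|}{2\pi}\,I_j(S,\theta)=\chi_\theta(z_S)\,\Lambda_{z_S}(S)\,e^{ij\Phi}+\widetilde O(\kappa^{-0.02}).
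\]

For a fixed $S$, Case~3 occurs on a set of $\theta$ of measure at most $4\kappa^{-0.48}$. The total error, integrated over $\mathcal G$ and averaged over $S$, is therefore $\widetilde O(\kappa^{-0.5})=o(b)$.
\end{proof}

\paragraph{Putting everything together.} The Fej\'er kernel $1+2\sum_{j=1}^{J-1}(1-j/J)\cos(j(\Phi-\Phi_0))$ is nonnegative. Integrate it against the measure of Lemma~\ref{lem:phase}, with $\Phi_0$ chosen so that $m_1e^{-i\Phi_0}=-|m_1|$. This gives
\[
2(1-1/J)\,|m_1(\theta)|\le m_0(\theta)+2\sum_{j=2}^{J-1}|m_j(\theta)|.
\]
By Lemmas~\ref{lem:higher} and~\ref{lem:phase}, the last sum has integral $o(b)$ over $\mathcal G$. Hence $\int_{\mathcal G}|m_1|\le(J/(J-1)+o(1))\,b$.

Let $d\varpi=d\theta/(2\pi|z_\theta|^2)$, which is the harmonic measure of the half-plane $\Re\tau>0$ at $\tau=1/2$, and put
\[
Q(\theta)=\frac\kappa b\,|G(-i\theta)|\,|K(z_\theta)|\,|z_\theta|^2.
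\]
Lemmas~\ref{lem:first} and~\ref{lem:phase} now give $\int_{\mathcal G}Q\,d\varpi\le J/(J-1)+o(1)$.

The function $G(\tau)K(1/2-\tau)$ is bounded and holomorphic, and it equals $G(1/2)$ at $\tau=1/2$. Also, $\int\log|z_\theta|\,d\varpi=0$, by the Poisson formula for $\log|\tau+1/2|$. Subharmonicity therefore yields
\[
\log\Bigl(\frac\kappa b\,|G(1/2)|\Bigr)\le\int_{\mathbb R}\log Q\,d\varpi.
\]
The complement of $\mathcal G$ has $\varpi$-measure $O((\log\kappa)^{-2})$, and $Q(\theta)=O(\kappa|z_\theta|^2)$ everywhere. So the complement contributes at most $o(1)$ to the integral. By Jensen's inequality, $\mathcal G$ contributes at most $\log(J/(J-1))+o(1)$. Together with the value of $G(1/2)$ in Lemma~\ref{lem:first}, this proves~\eqref{eq:goal}. Since $J$ is arbitrary, Lemma~\ref{lem:transfer} and~\eqref{eq:reduce} give the first assertion of the theorem.

For the second, \eqref{eq:sigma} shows that $\sigma_\kappa(v)\le v^\kappa/A_\kappa$ for all $v>0$, with equality when $v\le2$. For $2<u\le2\kappa/\log\kappa$, integrating~\eqref{eq:sigma} then gives
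\[
1-A_\kappa u^{-\kappa}\sigma_\kappa(u)\le\kappa\int_2^ue^{-2\kappa/v}\frac{dv}v\le\frac u2\,e^{-2\kappa/u}\le\frac1{\log\kappa}.
\]
Thus $F_g(u)\sigma_\kappa(u)\ge1-o(1)$, and~\eqref{eq:selberg} supplies the matching upper bound.
\end{proof}

\section{A lower bound for $\Delta_j(\theta)$}
\label{sec:integral}

It remains to prove that the integral~\eqref{eq:Delta} is positive. The integrand can be negative, because $ja$ may be closer to a multiple of $\pi$ than $a$ is. We show that $a$ does not spend enough time near such values.

\begin{theorem}
\label{thm:integral}
For every integer $j\ge2$ there is $c_j>0$ such that $\Delta_j(\theta)\ge c_j\min\{|\theta|,|\theta|^{-1}\}^2$ for all $\theta\ne0$.
\end{theorem}

By symmetry, we may assume $\theta>0$. Write $z=z_\theta$ and $r=e^{-t/2}$, so that $\alpha=1-re^{-i\theta t}$. We split the integral at $t_1=\pi/\theta$. The theorem follows by adding the bounds of the next two lemmas.

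\begin{lemma}
The interval $(0,t_1)$ contributes at least $c_j\min\{\theta,\theta^{-1}\}^2$ to $\Delta_j(\theta)$.
\end{lemma}

\begin{proof}
Put $q=-a'(t)/\theta$. From $a'=\Im(z/\alpha-z)$ we get
\[
W(1-q)=1-\frac{\tan a}{2\theta},\qquad a''=-\Im\frac{z^2}{4\sinh^2(zt/2)}.
\]
For $0<t<t_1$, the argument of $\sinh(zt/2)$ lies in $(0,\pi/2)$. Its tangent is $\tan(\theta t/2)/\tanh(t/4)>2\theta$, so it exceeds $\arg z$. Hence $a''>0$. It follows that $q$ decreases from $q(0)=1/2$ to $q(t_1)=1/(1+e^{t_1/2})>0$, and that $a$ decreases from $a_0=\arctan(2\theta)$ to $0$.

We may thus take $a$ as the variable of integration. The measure $W\,dt$ becomes
\[
\frac1{\theta\,q(1-q)}\Bigl(1-\frac{\tan a}{2\theta}\Bigr)\,da\qquad(0<a<a_0).
\]
Both $1-\tan a/(2\theta)$ and $1/(q(1-q))-4$ are nonnegative and nonincreasing in $a$. Moreover, for $0\le x\le\pi/2$,
\[
C_j(x):=\int_0^x\bigl(\sin^2(ja)-\sin^2a\bigr)\,da=\frac{j\sin(2x)-\sin(2jx)}{4j}\ge0.
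\]
So $\sin^2(ja)-\sin^2a$ has a nonnegative integral against any nonnegative nonincreasing weight. Replacing $1/(q(1-q))$ by $4$ therefore cannot increase the integral. Integrating by parts, we find that the contribution is at least
\[
\frac4\theta\int_0^{a_0}\Bigl(1-\frac{\tan a}{2\theta}\Bigr)C_j'(a)\,da=\frac2{\theta^2}\int_0^{a_0}\frac{C_j(a)}{\cos^2a}\,da.
\]
Since $C_j(a)\sim(j^2-1)a^3/3$ as $a\to0$, this is at least a positive constant times $a_0^4/\theta^2$. The lemma follows.
\end{proof}

\begin{lemma}
The interval $(t_1,\infty)$ makes a nonnegative contribution to $\Delta_j(\theta)$.
\end{lemma}

\begin{proof}
Put $r_1=e^{-t_1/2}$ and $r_*=\sin(\pi/(j+1))$. We always have $|a|\le\arcsin r$. If $r_1\le r_*$, then $\sin^2(ja)-\sin^2a=\sin((j-1)a)\sin((j+1)a)\ge0$ for $t\ge t_1$, and we are done. So assume $r_1>r_*$.

Let $h(t)=\sin^2(j\arcsin r)$ when $r\le r_*$, and $h(t)=0$ otherwise. The function $\sin(jx)/\sin x$ is positive and decreasing on $(0,\pi/j)$, so $\sin^2(ja)\ge hr^{-2}\sin^2a$. Also, $W\sin^2a=(\Im\alpha)^2/\Re\alpha$. The contribution is therefore at least $P-N$, where
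\[
P=\int_0^\infty\frac{h(t)\sin^2(\theta t)}{1-r\cos(\theta t)}\,dt,\qquad
N=\int_{t_1}^\infty\frac{r^2\sin^2(\theta t)}{1-r\cos(\theta t)}\,dt.
\]

To bound $N$, put $x=r\cos(\theta t)$ and $y=r\sin(\theta t)$. Since $y^2\le r^2(1-x^2)$,
\[
\frac{y^2}{1-x}=(1+x)\Bigl(y^2+\frac{x^2y^2}{1-x^2}\Bigr)\le y^2+r^2x^2+xy^2+r^2x^3.
\]
After shifting $t$ by $t_1$, the last two terms integrate to
\[
-\frac{r_1^3}4\int_0^\infty e^{-3t/2}\bigl(\cos\theta t-\cos3\theta t\bigr)\,dt-\frac{r_1^5}4\int_0^\infty e^{-5t/2}\bigl(3\cos\theta t+\cos3\theta t\bigr)\,dt.
\]
This is negative, because $\int_0^\infty e^{-ct}\cos(k\theta t)\,dt=c/(c^2+k^2\theta^2)$. The same formula, together with $1+1/(1+\theta^2)\le e^{\pi/\theta}=r_1^{-2}$, gives
\begin{equation}
\label{eq:N}
N\le\frac{r_1^2}2+\frac{r_1^4}4\Bigl(1+\frac1{1+\theta^2}\Bigr)\le\frac34\,e^{-\pi/\theta}.
\end{equation}
We compare this with $P$ in two cases.

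\emph{Case 1: $\theta\ge3/2$.} On their support, $h$ and $rh$ are log-concave functions of $\arcsin r$. So both are unimodal and have total variation at most $2$. Using $1/(1-x)\ge1+x$ and integrating the oscillating terms by parts, we get
\[
P\ge\frac12\int h\,dt-\frac12\int h\cos(2\theta t)\,dt+\int rh\sin^2(\theta t)\cos(\theta t)\,dt\ge\frac12\int h\,dt-\frac1{2\theta}-\frac2{3\theta}.
\]
Here
\[
\frac12\int h\,dt=\int_0^{j\pi/(j+1)}\sin^2v\;\frac{\cot(v/j)}j\,dv,
\]
which increases with $j$ and equals $15/16$ for $j=2$. Thus $P-N\ge\frac{15}{16}-\frac7{6\theta}-\frac34e^{-\pi/\theta}$. The right side is a concave function of $1/\theta$. It equals $3/16$ at $1/\theta=0$ and exceeds $0.06$ at $1/\theta=2/3$, so it is positive in between.

\emph{Case 2: $\theta<3/2$.} Now $r_*<r_1<e^{-\pi/3}<1/2$, so $j\ge6$. The set on which $\pi/4\le j\arcsin r\le3\pi/4$ is an interval of $t$ of length $2\log(3-4\sin^2(\pi/(4j)))\ge2$. On it, $h\ge1/2$ and $1-r\cos(\theta t)\le3/2$. The integral of $\sin^2(\theta t)$ over any interval of length $2$ is at least
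\[
1-\frac{\sin(2\theta)}{2\theta}\ge\frac{2\theta^2}3-\frac{2\theta^4}{15}\ge\frac{\theta^2}3.
\]
Hence $P\ge\theta^2/9$. On the other hand, $e^{-\pi/\theta}\le(2\theta/(\pi e))^2$, so~\eqref{eq:N} gives $N\le\theta^2/20$. Thus $P>N$ in this case as well.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AO}
N.~C. Ankeny and H.~Onishi.
\newblock The general sieve.
\newblock {\em Acta Arithmetica}, 10:31--62, 1964.

\bibitem{BGP}
Itai Benjamini, Ori Gurel-Gurevich, and Ron Peled.
\newblock On $k$-wise independent distributions and Boolean functions.
\newblock arXiv:1201.3261, 2012.

\bibitem{Brady}
Zarathustra Brady.
\newblock {\em Sieves and Iteration Rules}.
\newblock PhD thesis, Stanford University, 2017.

\bibitem{CGJ}
Ioannis Caragiannis, Nick Gravin, and Zhile Jiang.
\newblock On the satisfiability of random $3$-SAT formulas with $k$-wise independent clauses.
\newblock arXiv preprint, November 2024.

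\bibitem{DH}
Harold~G. Diamond, H.~Halberstam, and William~F. Galway.
\newblock {\em A Higher-Dimensional Sieve Method}.
\newblock Cambridge University Press, 2008.

\bibitem{Garnett}
John~B. Garnett.
\newblock {\em Bounded Analytic Functions}.
\newblock Springer, revised first edition, 2007.

\bibitem{HR}
H.~Halberstam and H.-E. Richert.
\newblock {\em Sieve Methods}.
\newblock Academic Press, 1974.

\bibitem{HB}
D.~R. Heath-Brown.
\newblock Lectures on sieves.
\newblock arXiv:math/0209360, 2002.

\bibitem{Iwaniec}
Henryk Iwaniec.
\newblock Rosser's sieve.
\newblock {\em Acta Arithmetica}, 36:171--202, 1980.

\bibitem{PYY}
Ron Peled, Ariel Yadin, and Amir Yehudayoff.
\newblock The maximal probability that $k$-wise independent bits are all 1.
\newblock {\em Random Structures and Algorithms}, 38(4):502--525, 2011.

\bibitem{Selberg}
Atle Selberg.
\newblock Lectures on sieves.
\newblock In {\em Collected Papers, Volume II}. Springer, 1991.

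\end{thebibliography}

\end{document}
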